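\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Entire and ancient solutions of the critical semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small
{\bfseries Abstract.}
We classify positive solutions of $u_t=\Delta u+u^p$ on $\R^N$,
$p=(N+2)/(N-2)$, which exist for all large negative times. For $N=3$ we prove
that, up to translations and scaling, exactly four of them stay bounded as
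$t\to-\infty$: the spatially constant solution, the Aubin--Talenti steady
state, and two solutions emanating from that steady state. Hence a positive
bounded entire solution is either stationary or the unique connection from a
steady state to zero. No symmetry, spatial decay or energy bound is assumed.
In every dimension $N\ge3$ we obtain the same classification of entire
solutions under the assumption of finite Gaussian energy, and we classify the
positive ancient solutions that stay bounded in $L^\infty\cap\dot H^1$. In all
these results the supremum norm may grow like $|t|^\gamma$ with $\gamma<1/2$.
}\end{quote}

\tableofcontents

%-----------------------------------------------------------------
\section{Introduction}

When a solution of a superlinear parabolic equation is rescaled around points
where it is large, the limit is a solution with an infinite past. A complete
list of such solutions therefore describes how arbitrary solutions can become
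large. We study this classification problem for the equation
\begin{equation}\label{eq}
u_t=\Delta u+u^p,\qquad x\in\R^N,\ t\in(-\infty,T),
\end{equation}
where $p>1$ and $T\le\infty$. Solutions are classical, and bounded on
$\R^N\times[t_1,t_2]$ whenever $-\infty<t_1<t_2<T$. We call them
\emph{ancient}, and \emph{entire} if $T=\infty$. Set
$$\beta:=1/(p-1),\qquad \kappa:=\beta^\beta .$$
By the \emph{symmetries} of \eqref{eq} we mean the translations in $x$ and $t$
and the scalings $u\mapsto\lambda^{2\beta}u(\lambda x,\lambda^2t)$. We do not
distinguish a solution from its restrictions to smaller time intervals.

Let $N\ge3$. Below the Sobolev exponent $p_S:=(N+2)/(N-2)$ the problem has
been solved. The following theorem combines results of Quittner \cite{Q} and
of Merle and Zaag \cite{MZ}; see \cite{BV,PQS2} for earlier cases.

\begin{theorem}\label{thm-sub}
If $p<p_S$, then every positive solution of \eqref{eq} has the form
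$\kappa(T^*-t)^{-\beta}$ with $T\le T^*<\infty$.
\end{theorem}

For $p>p_S$ there are more solutions. Fila and Yanagida \cite{FY} found entire
solutions homoclinic to zero for $p$ between $p_S$ and the Lepin exponent
$p_L$. Pol\'a\v cik and Quittner \cite{PQ} asked which positive entire
solutions exist for $p\ge p_S$ besides the steady states. They proved that for
$p>p_L$ there are none that are bounded and radial, and they described the
radial ancient solutions in two supercritical ranges. Without radial symmetry,
Liouville theorems for $p>p_S$ are known under pointwise bounds by steady
states (see \cite{FY} and the references in \cite{PQ}), or for solutions close
to the spatially constant one at large scales \cite{WWW}.

This paper deals with the exponent that separates these two theories.
\emph{From now on $p=p_S$}, so that $\beta=(N-2)/4$. By the theorem of
Caffarelli, Gidas and Spruck \cite{CGS}, the positive steady states are the
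\emph{bubbles}
$$W_{\xi,\lambda}(x):=\lambda^{-2\beta}W\Bigl(\frac{x-\xi}\lambda\Bigr),\qquad
W(x):=\frac{(N(N-2))^{\beta}}{(1+|x|^2)^{2\beta}} .$$
Fila and Yanagida \cite{FY} constructed a connection from $W$ to zero. Collot,
Merle and Rapha\"el \cite{CMR} constructed two positive radial solutions $Q^+$
and $Q^-$ that tend to $W$ as $t\to-\infty$. The solution $Q^+$ increases in
time and blows up, while $Q^-$ is entire and decreases to zero (see
Proposition~\ref{prop-Q}). They also proved a local uniqueness theorem in the
space $\dot H^1:=\{z\in L^{p+1}(\R^N):\nabla z\in L^2(\R^N)\}$.

\begin{theorem}\label{thm-CMR}
Let $N\ge7$. An ancient solution whose $\dot H^1$-distance from the set of
bubbles is sufficiently small for all $t\le0$ is, up to the symmetries, one of
$W$, $Q^+$, $Q^-$.
\end{theorem}

Our aim is a global classification. Some restriction on the size of $u$ is
needed for this: for $N\ge7$, Sun, Wei and Zhang \cite{SWZ} found positive
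ancient towers of bubbles, and a tower of two has supremum norm of order
$|t|^{(N-2)/(N-6)}$. We assume
\begin{equation}\label{growth}
\|u(\cdot,t)\|_\infty=O(|t|^\gamma)\ \text{ as }t\to-\infty,
\quad\text{for some }\gamma\in[0,1/2).
\end{equation}
In three dimensions nothing else is needed. Our main result is the following
parabolic counterpart of the Caffarelli--Gidas--Spruck theorem.

\begin{theorem}\label{thm1}
Let $N=3$, $p=5$, and let $u$ be a positive solution of \eqref{eq} satisfying
\eqref{growth}. Then, up to the symmetries, $u$ is one of
$$\kappa(-t)^{-1/4},\qquad W,\qquad Q^+,\qquad Q^- .$$
\end{theorem}

\begin{corollary}\label{cor1}
Up to the symmetries, $W$ and $Q^-$ are the only positive bounded solutions of
$u_t=\Delta u+u^5$ on $\R^3\times\R$.
\end{corollary}

Thus all these solutions are radially symmetric and monotone in time. There
are no positive bounded homoclinic solutions, nonstationary periodic solutions
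or traveling waves of nonzero speed, and no connections between two bubbles.

To state our result in general dimension, we use the similarity variables
$$y:=\frac{x-a}{\sqrt{\tau-t}},\qquad s:=-\log(\tau-t),\qquad
v_{a,\tau}(y,s):=(\tau-t)^\beta u(x,t)$$
with center $(a,\tau)\in\R^N\times\R$. The function $v=v_{a,\tau}$ solves
\begin{equation}\label{eq-v}
v_s=\Delta v-\frac y2\cdot\nabla v-\beta v+v^p .
\end{equation}
Set $\varrho(y):=e^{-|y|^2/4}$ and
$$e(z):=\frac{|\nabla z|^2}2-\frac{z^{p+1}}{p+1},\qquad J(z):=\int e(z),\qquad
E(z):=\int\Bigl(e(z)+\frac\beta2z^2\Bigr)\varrho .$$
The functional $E$ is nonincreasing along solutions of \eqref{eq-v}, so we can
define the \emph{Gaussian energy}
$$\cE(u):=\lim_{s\to-\infty}E(v_{0,0}(\cdot,s))\le\infty .$$
The condition $\cE(u)<\infty$ involves no smallness and does not require decay
in $x$. For example, it holds for the spatially constant solutions.

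\begin{theorem}\label{thm2}
Let $N\ge3$, $p=p_S$, and let $u$ be a positive solution of \eqref{eq}
satisfying \eqref{growth} and $\cE(u)<\infty$. Then one of the following holds:
\begin{itemize}
\item[\rm(i)] up to the symmetries, $u$ is one of $W$, $Q^+$, $Q^-$;
\item[\rm(ii)] $T<\infty$, and $v_{0,0}(\cdot,s)\to\kappa$ in
$L^2(\R^N;\varrho\,dy)$ as $s\to-\infty$.
\end{itemize}
In particular, if $u$ is entire, then it is $W$ or $Q^-$ up to the symmetries.
\end{theorem}

The next statement replaces the closeness assumption of Theorem~\ref{thm-CMR}
by a bound, for positive solutions satisfying \eqref{growth}, and it holds in
all dimensions.

\begin{corollary}\label{cor2}
Let $N\ge3$, $p=p_S$, and let $u$ be a positive solution of \eqref{eq}
satisfying \eqref{growth}. If $u(\cdot,t_n)$ is bounded in $\dot H^1$ for some
sequence $t_n\to-\infty$, then $u$ is one of $W$, $Q^+$, $Q^-$ up to the
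symmetries.
\end{corollary}

Indeed, the similarity transformation preserves the $\dot H^1$-norm, $E$ is
bounded on bounded subsets of $\dot H^1$, and $\kappa\notin L^{p+1}(\R^N)$.

The proofs have two main new ingredients. The first is an inequality of
{\L}ojasiewicz type near sums of bubbles (Lemma~\ref{lem-Loj}), which prevents
the bubbles from separating quickly as $t\to-\infty$. It needs no modulation
equations, and this is why it works in all dimensions. For the forward
dynamics of several bubbles when $N\ge7$, see Wang and Wei \cite{WW} and Kim
and Merle \cite{KM}. The second ingredient is a universal bound for $\cE(u)$
when $N=3$ (Proposition~\ref{prop-bound}), which excludes solutions containing
infinitely many bubbles.

\begin{remark}{\rm
For $N\ge4$ two questions remain open. We do not know whether \eqref{growth}
implies $\cE(u)<\infty$, and we do not classify the solutions in case (ii) of
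Theorem~\ref{thm2}. A formal computation suggests that for $N\ge7$ this case
contains solutions close to $W+\kappa|t|^{-\beta}$, so the list in
Theorem~\ref{thm1} may be incomplete in high dimensions. We also do not claim
that the exponent $1/2$ in \eqref{growth} is optimal.}
\end{remark}

Section~\ref{sec-pre} collects facts about the energy, sums of bubbles, and
the solutions $Q^\pm$. Theorem~\ref{thm2} is proved in Section~\ref{sec-2}
and Theorem~\ref{thm1} in Section~\ref{sec-1}; each proof begins with an
outline. Section~\ref{sec-appl} gives an application to solutions in arbitrary
domains.

%-----------------------------------------------------------------
\section{Preliminaries}\label{sec-pre}

We write $u(t)$ for $u(\cdot,t)$ and $\|\cdot\|_r$ for the norm of
$L^r(\R^N)$. The letters $c,C$ denote positive constants. The spaces
$L^2_\varrho$ and $H^1_\varrho$ are taken with the weight $\varrho$, and
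$\|\cdot\|_\varrho$ is the norm of $L^2_\varrho$. Recall that the embedding
$H^1_\varrho\subset L^2_\varrho$ is compact and that
\begin{equation}\label{weight}
\||y|z\|_\varrho\le C\|z\|_{H^1_\varrho}.
\end{equation}

\subsection{Lyapunov functional and universal estimates}

Let $u$ be a positive solution of \eqref{eq}. Each $v=v_{a,\tau}$ satisfies
\begin{equation}\label{dE}
\frac d{ds}E(v)=-\|v_s\|_\varrho^2,\qquad
\int vv_s\varrho=-2E(v)+\frac2N\int v^{p+1}\varrho .
\end{equation}
Since $p=p_S$, the value $E(v_{a,\tau}(s))$ equals
$$\Theta_{a,\tau}(t):=\int\Bigl(e(u(t))+\frac{\beta u(t)^2}{2(\tau-t)}\Bigr)
e^{-\frac{|x-a|^2}{4(\tau-t)}}\,dx .$$
This is a nonincreasing function of $t<\min(\tau,T)$.

\begin{proposition}\label{prop-GK}
There is a continuous increasing function $\omega$, depending only on $N$,
with $\omega(0)=0$ and the following property. If $\tau\le T$ and
$v=v_{a,\tau}$, then for all $s\in\R$ we have $E(v(s))\ge0$,
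\begin{gather}
\int v(s)\varrho\le\kappa\int\varrho,\label{Kaplan}\\
\int_s^{s+1}\!\!\int\bigl(|\nabla v|^2+v^2+v^{p+1}\bigr)\varrho
\le\omega\bigl(E(v(s))\bigr).\label{GK}
\end{gather}
\end{proposition}

Estimate \eqref{Kaplan} is Kaplan's argument: the $\varrho$-mean $\bar v$ of
$v$ satisfies $\bar v'\ge\bar v^p-\beta\bar v$ and exists for all $s$. The
other statements are due to Giga and Kohn \cite{GK87}; see also
\cite[Proposition~23.8]{QS}.

Let $v=v_{0,0}$. We call a sequence $s_n\to-\infty$, and the corresponding
sequence $t_n=-e^{-s_n}$, \emph{good} if $\|v_s(s_n)\|_\varrho\to0$. Suppose
that $\cE(u)<\infty$. Then $\int_{-\infty}\|v_s\|_\varrho^2\,ds<\infty$. Hence
a good sequence can be selected from any sequence of sets of values of $s$
that tend to $-\infty$ and have measure bounded below. Moreover, \eqref{dE}
and H\"older's inequality show that along every good sequence
\begin{equation}\label{goodbd}
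\int\bigl(|\nabla v|^2+v^2+v^{p+1}\bigr)(s_n)\,\varrho\le C .
\end{equation}

\begin{lemma}\label{lem-center}
Assume \eqref{growth} and $\cE(u)<\infty$. Then for every $(a,\tau)$ we have
$\Theta_{a,\tau}(t)\to\cE(u)$ as $t\to-\infty$. In particular,
$\Theta_{a,\tau}\le\cE(u)$, and $\cE(u)$ is unchanged by the symmetries.
\end{lemma}

\begin{proof}
Take a good sequence. On the set $|x|\le|t_n|^{3/4}$, the ratio of the
Gaussian weights in $\Theta_{a,\tau}(t_n)$ and $\Theta_{0,0}(t_n)$ tends to
$1$ uniformly. The complement contributes $o(1)$ to both integrals, because
$\|u(t)\|_\infty$ and, by parabolic estimates, $\|\nabla u(t)\|_\infty$ grow
at most polynomially. Now \eqref{goodbd} gives
$\Theta_{a,\tau}(t_n)-\Theta_{0,0}(t_n)\to0$.
\end{proof}

\subsection{Sums of bubbles}\label{subsec-bub}

Given bubbles $W_i=W_{\xi_i,\lambda_i}$, $i=1,\dots,k$, set
\begin{gather*}
\sigma:=\sum_iW_i,\qquad h:=\sigma^p-\sum_iW_i^p,\qquad
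Z_i:=\lambda_i\partial_{\lambda_i}W_i,\\
q_{ij}:=\Bigl(\frac{\lambda_i\lambda_j}
{\lambda_i^2+\lambda_j^2+|\xi_i-\xi_j|^2}\Bigr)^{2\beta},\qquad
q:=\max_{i\ne j}q_{ij},\qquad D:=\max_i(|\xi_i|+\lambda_i),
\end{gather*}
with $q:=0$ if $k=1$. Note that $|Z_i|\le CW_i$ and
$\Delta Z_i+pW_i^{p-1}Z_i=0$. A sequence of nonnegative functions
$u_n\in\dot H^1$ is a \emph{$k$-bubble sequence} if there are parameters,
depending on $n$, such that $q\to0$ and $\|\nabla(u_n-\sigma)\|_2\to0$. We
usually omit the index $n$. We use the following known facts.

\begin{itemize}
\item[(B1)] If $u_n\ge0$ is bounded in $\dot H^1$, $\Delta u_n+u_n^p\to0$ in
the dual of $\dot H^1$, and $J(u_n)$ has a positive limit, then this limit is
$kJ(W)$ for an integer $k\ge1$, and $u_n$ is a $k$-bubble sequence
(Struwe \cite{St}).
\item[(B2)] For a $k$-bubble sequence and large $n$, the parameters can be
chosen so that $u_n-\sigma$ is orthogonal in $\dot H^1$ to all $Z_i$ and
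$\partial_{x_l}W_i$ (see \cite{BC} and \cite[Section~1.2]{DSW}). We always
make this choice. The functions $Z_i$, $\partial_{x_1}W_i,\dots,
\partial_{x_N}W_i$ span the kernel of $\Delta+pW_i^{p-1}$ in $\dot H^1$
\cite{BE}.
\item[(B3)] As $q\to0$, we have $\int W_j^pW_i\le Cq_{ij}$ for $j\ne i$, and
$$\int hZ_i=\sum_{j\ne i}\int W_j^pZ_i+o(q).$$
If $j\neq i$ and $\lambda_i\le\lambda_j$, then $\int W_j^pZ_i\ge cq_{ij}$.
(See \cite{Ba} and \cite[Section~2 and Appendix]{DSW}; there the scale
parameter is $1/\lambda_i$.)
\end{itemize}
At a point where $W_i\ge W_j$ are the two largest bubbles, we have
$0\le h\le CW_i^{p-1}W_j$, hence $h^{(p+1)/p}\le CW_i^pW_j$. Thus (B3) gives
\begin{equation}\label{est-h}
\|h\|_{(p+1)/p}\le Cq^{p/(p+1)}=o(\sqrt q),\qquad J(\sigma)=kJ(W)+O(q).
\end{equation}

\subsection{Solutions emanating from $W$}

The operator $L:=\Delta+pW^{p-1}$ in $L^2(\R^N)$ has exactly one positive
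eigenvalue $\mu$. It is simple, its normalized eigenfunction $Y>0$ is radial
and decays exponentially, and $L\le0$ on the orthogonal complement of $Y$
(see \cite{CMR}). Let $X:=L^2\cap L^\infty$. The existence part of the next
proposition is essentially \cite[Proposition~3.1]{CMR}. We give a proof in the
form that we need.

\begin{proposition}\label{prop-Q}
There are unique positive ancient solutions $Q^\pm$ with
$$\|Q^\pm(t)-W\mp e^{\mu t}Y\|_X=o(e^{\mu t})\quad\text{as }t\to-\infty .$$
They are radial. The solution $Q^-$ is entire and decreases to zero, and $Q^+$
increases and blows up in finite time. If a positive ancient solution
satisfies
\begin{equation}\label{fast}
\|u(t)-W\|_X=O(|t|^{-m})\ \text{ as }t\to-\infty,\ \text{ for every }m,
\end{equation}
then $u$ is $W$ or a time translate of $Q^+$ or $Q^-$.
\end{proposition}

\begin{proof}
Set $\cN(z):=(W+z)_+^p-W^p-pW^{p-1}z$. On the ball of radius $r\le1$ in $X$,
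the map $\cN$ has Lipschitz constant at most $Cr^{\min(1,p-1)}$. Also,
$\|e^{tL}\|_{X\to X}\le Ce^{\mu t}$. Hence, for $b\in\R$ and $t_0$ sufficiently
negative, the equation
$$z(t)=be^{\mu t}Y+\int_{-\infty}^te^{(t-t')L}\cN(z(t'))\,dt'$$
can be solved by contraction in the norm
$\sup_{t\le t_0}e^{-\mu t}\|z(t)\|_X$. This gives a radial solution
$U_b=W+be^{\mu t}Y+o(e^{\mu t})$, which is positive by the maximum principle.

Let now $z$ be the difference of two solutions satisfying \eqref{fast}. Then
$z_t=Lz+Vz$, where $\nu(t):=\|V(t)\|_\infty=O(t^{-2})$. The functions
$\alpha:=\int zY$ and $\zeta:=\|z-\alpha Y\|_2$ satisfy
$$|\alpha'-\mu\alpha|\le\nu(|\alpha|+\zeta),\qquad
\zeta'\le\nu(|\alpha|+\zeta).$$
On a half-line $t\le t_0$ where $\nu<\mu/4$, the inequality $\zeta\le|\alpha|$
is preserved forward in time. If it failed at some $t_1\le t_0$, it would fail
for all $t\le t_1$. Then $\zeta'\le2\nu\zeta$ and $\zeta(-\infty)=0$ would give
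$\zeta(t_1)=0$, which is absurd. So $|\alpha'-\mu\alpha|\le2\nu|\alpha|$ for
$t\le t_0$. Consequently $e^{-\mu t}\alpha(t)$ has a finite limit at
$-\infty$, and this limit is zero only if $z\equiv0$.

Apply this to $u-W$, call the limit $b$, and then apply it to $u-U_b$. We get
$u=U_b$. In particular, $U_0=W$, and for $b\ne0$ the solution $U_b$ is a time
translate of one of $Q^\pm:=U_{\pm1}$.

If $z=U_b-U_{b'}$ with $b>b'$, then its negative part satisfies
$\|z_-\|_2=o(e^{\mu t})$ and $\frac d{dt}\|z_-\|_2\le(\mu+\nu)\|z_-\|_2$. Hence
$z\ge0$, which gives the monotonicity of $Q^\pm$. So $Q^-<W$ is entire and
decreases to a radial steady state below $W$. This steady state is zero, since
any two radial bubbles intersect. Finally, $\cN\ge0$ implies
$\int(Q^+-W)Y\ge e^{\mu t}$. If $Q^+$ were entire, \eqref{Kaplan} would bound
its integrals over all unit balls, a contradiction.
\end{proof}

%-----------------------------------------------------------------
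\section{Proof of Theorem~\ref{thm2}}\label{sec-2}

Throughout this section $u$ satisfies the hypotheses of Theorem~\ref{thm2} and
$v=v_{0,0}$. By Lemma~\ref{lem-center} we may assume that $T>0$.

Here is the plan. A Pohozaev identity shows that $v$ tends to $0$ or to
$\kappa$ as $s\to-\infty$. In the first case we prove that $u(t)$ belongs to
$\dot H^1$ and that, along good sequences, it is close to a sum of $k$ bubbles
and has energy at most $kJ(W)$. The difficulty is that the size $D$ of this
configuration could be almost as large as $\sqrt{|t|}$, in which case the
bubbles would hardly interact. We show that the missing energy is
$o(D)\|u_t\|_2$. Since bubbles can move or expand only by dissipating energy,
this gives $D\le|t|^{o(1)}$ and $q\le|t|^{-1+o(1)}$. For $k\ge2$, one of the
bubbles is then higher than \eqref{growth} allows. For $k=1$ we obtain
\eqref{fast}.

\subsection{The backward limit}

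\begin{lemma}\label{lem-limit}
There is $v_-\in\{0,\kappa\}$ such that $v(s)\to v_-$ in $L^2_\varrho$ as
$s\to-\infty$. If $T=\infty$, then $v_-=0$. Along every good sequence, the
functions $v_n:=v(s_n)$ satisfy
\begin{equation}\label{conc}
\int|y|^2\bigl(|\nabla v_n|^2+|v_n-v_-|^2+|v_n-v_-|^{p+1}\bigr)\varrho\to0 .
\end{equation}
If $v_-=0$, then $\cE(u)=kJ(W)$ for an integer $k\ge1$, and $\chi v_n$ is a
$k$-bubble sequence for every nonnegative $\chi\in C_c^\infty(\R^N)$ equal to
$1$ near the origin.
\end{lemma}

\begin{proof}
Multiplying \eqref{eq-v} by $v\varrho$, $|y|^2v\varrho$ and
$(y\cdot\nabla v)\varrho$, we obtain
\begin{align}
\int v_sv\varrho&=\int\bigl(v^{p+1}-|\nabla v|^2-\beta v^2\bigr)\varrho,\notag\\
\int v_s|y|^2v\varrho&=\int|y|^2\bigl(v^{p+1}-|\nabla v|^2-\beta v^2\bigr)\varrho
+\int\Bigl(N-\frac{|y|^2}2\Bigr)v^2\varrho,\label{id2}\\
\int v_s(y\cdot\nabla v)\varrho&=-\int|\nabla v|^2\varrho
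+\int\Bigl(N-\frac{|y|^2}2\Bigr)\Bigl(e(v)+\frac\beta2v^2\Bigr)\varrho.\notag
\end{align}
Add these with the coefficients $N/(p+1)$, $-1/(2(p+1))$ and $1$. The result
is the time-dependent form of the identity of Giga and Kohn \cite{GK85}:
$$\frac1{2N}\int|y|^2|\nabla v|^2\varrho
=-\int v_s\Bigl(y\cdot\nabla v+\frac{2N-|y|^2}{2(p+1)}\,v\Bigr)\varrho .$$
By \eqref{weight} and \eqref{goodbd},
$\||y|^2v_n\|_\varrho\le C(1+\||y|\nabla v_n\|_\varrho)$. Hence
$\||y|\nabla v_n\|_\varrho\to0$, and $\||y|^2v_n\|_\varrho$ is bounded.

It follows that a subsequence of $v_n$ converges in $L^2_\varrho$ to a
constant. By \eqref{goodbd} this constant is a steady state of \eqref{eq-v},
so it is $0$ or $\kappa$. Any sequence of unit intervals tending to $-\infty$
contains a good sequence, and the oscillation of $v$ in $L^2_\varrho$ on these
intervals tends to zero. Therefore $v(s)$ converges to one of the two
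constants. We also get $\||y|(v_n-v_-)\|_\varrho\to0$, and then \eqref{id2}
gives $\int|y|^2v_n^{p+1}\varrho\to\int|y|^2v_-^{p+1}\varrho$. This proves
\eqref{conc}.

If $T=\infty$, we may use \eqref{Kaplan} with $\tau=3|t|$. It reads
$4^\beta\int v(2y,s)\varrho\,dy\le\kappa\int\varrho$, which excludes
$v_-=\kappa$.

Let $v_-=0$ and $z_n:=\chi v_n$. By \eqref{conc} and \eqref{eq-v}, we have
$J(z_n)-E(v_n)\to0$ and $\Delta z_n+z_n^p\to0$ in $L^{(p+1)/p}$. Moreover,
$\cE(u)>0$ by \eqref{GK}. The last assertion now follows from (B1).
\end{proof}

If $v_-=\kappa$, we are in case (ii) of the theorem. \emph{In the rest of this
section we assume $v_-=0$.}

\subsection{Decay at infinity and finiteness of the energy}

\begin{lemma}\label{lem-decay}
$\sup\{|x|^{2\beta}u(x,t):|x|\ge\sqrt{|t|}\}\to0$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Let $r_n\to\infty$ and $u_n(x,t):=r_n^{2\beta}u(r_nx,r_n^2t)$. We must show
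that $u_n\to0$ uniformly on $\{|x|=1,\ -1\le t\le0\}$. Since $v_-=0$, we have
$u_n\to0$ in $L^2_{loc}(\R^N\times(-\infty,0))$. By parabolic estimates it is
enough to show that $u_n$ is bounded on
$\{3/4\le|x|\le3/2,\ -3/2\le t\le0\}$.

Suppose it is not. The doubling lemma \cite[Lemma~5.1]{PQS1} gives, along a
subsequence, points $(a_n,\tau_n)$ with $1/2\le|a_n|\le2$, $-2\le\tau_n\le0$,
and numbers $\ell_n\to0$, such that
$$u_n(a_n,\tau_n)=\ell_n^{-2\beta},\qquad u_n\le C\ell_n^{-2\beta}\ \text{ in }
B_{\ell_n}(a_n)\times[\tau_n-\ell_n^2,\tau_n].$$
Then $u_n\ge\ell_n^{-2\beta}/2$ on a smaller backward cylinder of radius
$c\ell_n$. Let $\Theta_n$ be the function $\Theta_{a_n,\tau_n}$ associated with
$u_n$. By \eqref{GK} and monotonicity, there is $\delta_0>0$ such that
\begin{equation}\label{lowerTheta}
\Theta_n(t)\ge\delta_0\quad\text{for }t\le\tau_n-\ell_n^2 .
\end{equation}

Fix a small $\theta>0$ and set $I_n:=[\tau_n-2\theta,\tau_n-\theta]$. By
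\eqref{GK} and Lemma~\ref{lem-center},
$$\frac1\theta\int_{I_n}\int_{B_{\sqrt\theta}(b)}
\Bigl(|\nabla u_n|^2+\frac{u_n^2}\theta\Bigr)\le C\qquad(b\in\R^N),$$
with $C$ independent of $\theta$. Hence, for at least half of the times
$t\in I_n$, the region $|x-a_n|\ge1/4$ contributes at most $Ce^{-c/\theta}$ to
$\Theta_n(t)$. Among these times choose $t_n'$ so that $r_n^2t_n'$ is a good
sequence. By \eqref{conc}, the ball $|x-a_n|\le1/4$ contributes $o(1)$ to
$\Theta_n(t_n')$. For small $\theta$ this contradicts \eqref{lowerTheta}.
\end{proof}

\begin{lemma}\label{lem-finite}
We have $u(t)\in\dot H^1$ for all $t<T$, and $u(t_n)$ is a $k$-bubble sequence
whenever $t_n$ is good. Moreover,
\begin{equation}\label{dissip}
kJ(W)-J(u(t))=\int_{-\infty}^t\|u_t\|_2^2,
\end{equation}
and for all large negative $t$,
\begin{equation}\label{avgrad}
\int_{2t}^t\|\nabla u\|_2^2\le C|t| .
\end{equation}
\end{lemma}

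\begin{proof}
Let $t_n$ be good, and let $\chi$ be a cutoff function equal to $1$ on $B_1$
and supported in $B_2$. Split $u(t_n)=z_n+\zeta_n$, where
$z_n:=\chi(x/\sqrt{|t_n|})u(t_n)$. By Lemma~\ref{lem-limit}, $z_n$ is a
$k$-bubble sequence and $J(z_n)\to\cE(u)$.

Set $G_R(x):=e^{-|x|^2/(4R^2)}$. The bound $\Theta_{0,t_n+R^2}(t_n)\le\cE(u)$
and \eqref{conc} give, uniformly in $R>0$,
$$\int\Bigl(e(\zeta_n)+\frac{\beta\zeta_n^2}{2R^2}\Bigr)G_R
\le\cE(u)-\int e(z_n)G_R+o(1).$$
Lemma~\ref{lem-decay} gives $\zeta_n^{p+1}\le o(1)\zeta_n^2/|x|^2$. Integrating
$\zeta_n^2$ against $\dv(xG_R/|x|^2)$ yields the Hardy inequality
$$\int\frac{\zeta_n^2}{|x|^2}G_R
\le C\int\Bigl(|\nabla\zeta_n|^2+\frac{\zeta_n^2}{R^2}\Bigr)G_R .$$
So, for large $n$, the negative term in $e(\zeta_n)$ can be absorbed. Letting
$R\to\infty$, we find
$$c\int\bigl(|\nabla\zeta_n|^2+\zeta_n^{p+1}\bigr)\le\cE(u)-J(z_n)+o(1)\to0 .$$
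Thus $u(t_n)$ is a $k$-bubble sequence and $J(u(t_n))\to kJ(W)$. A bounded
solution with initial data in $\dot H^1$ stays in $\dot H^1$ and satisfies
$\frac d{dt}J(u)=-\|u_t\|_2^2$. This proves \eqref{dissip}.

By \eqref{dissip}, Lemma~\ref{lem-decay} and Hardy's inequality,
$$\frac12\|\nabla u(t)\|_2^2\le kJ(W)+\int_{|x|\le\sqrt{|t|}}u(t)^{p+1}
+o(1)\|\nabla u(t)\|_2^2 .$$
Now \eqref{avgrad} follows from \eqref{GK}.
\end{proof}

\subsection{An inequality of {\L}ojasiewicz type}

The proof of the next lemma uses Bahri's method \cite{Ba} of testing with the
dilation of a concentrated bubble, as in \cite{DSW}, where $q$ is bounded by
the $\dot H^{-1}$-norm of $\Delta u+u^p$. We need the $L^2$-norm, which is the
one controlled by the flow, together with a factor $o(D)$. The one-sided
energy bound makes this possible. Inequalities of this kind near trees of
bubbles were used for the harmonic map flow by Topping \cite{To}.

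\begin{lemma}\label{lem-Loj}
Let $u_n$ be a $k$-bubble sequence with $J(u_n)\le kJ(W)$ and
$f:=\Delta u_n+u_n^p\in L^2(\R^N)$. Then there are $\eps_n\to0$ such that, for
large $n$,
\begin{equation}\label{Loj}
q+kJ(W)-J(u_n)\le\eps_nD\|f\|_2 .
\end{equation}
If $k=1$, then also $J(W)-J(u_n)\le CD^2\|f\|_2^2$ for large $n$.
\end{lemma}

\begin{proof}
Set $z:=u_n-\sigma$ and $\delta^2:=q+\|\nabla z\|_2^2$. Then $\delta\to0$ and
\begin{equation}\label{eq-z}
\Delta z+(u_n^p-\sigma^p)+h=f .
\end{equation}
Since $J'(\sigma)z=-\int hz$, Taylor's formula and \eqref{est-h} give
\begin{equation}\label{expand}
J(u_n)=kJ(W)+\frac12\|\nabla z\|_2^2+O\Bigl(q+\int\sigma^{p-1}z^2\Bigr)
+o(\delta^2).
\end{equation}
In particular, $kJ(W)-J(u_n)\le C\delta^2$.

We claim that along any subsequence on which $\delta>0$ and
$D\|f\|_2=o(\delta)$,
\begin{equation}\label{claim}
\int\sigma^{p-1}z^2=o(\delta^2)\qquad\text{and}\qquad\delta^2\le Cq .
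\end{equation}
Fix $i$, and translate and rescale so that $W_i=W$. The $L^2$-norm of $f$
becomes $\lambda_i\|f\|_2=o(\delta)$, and the other bubbles tend to zero
locally in measure. Write $u_n^p-\sigma^p=Vz$. Then $V$ is bounded in
$L^{N/2}$ and tends to $pW^{p-1}$ locally in measure, hence in
$L^{(p+1)/p}_{loc}$, as $(p+1)/p<N/2$. By \eqref{eq-z} and \eqref{est-h}, every
weak limit of $z/\delta$ in $\dot H^1$ lies in the kernel of $\Delta+pW^{p-1}$.
By (B2) it is zero. Therefore $\int W_i^{p-1}z^2=o(\delta^2)$ for each $i$,
which is the first relation in \eqref{claim}. The second one follows from the
first, \eqref{expand}, and the assumption $J(u_n)\le kJ(W)$.

If $k=1$, then $q=0$ and \eqref{claim} is impossible. Hence
$\delta\le CD\|f\|_2$ for large $n$, and both assertions follow.

Let $k\ge2$. It suffices to show that $D\|f\|_2/\delta^2\to\infty$. Otherwise
$D\|f\|_2\le C\delta^2$ along a subsequence, so \eqref{claim} holds and
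$D\|f\|_2\le Cq$. We may assume that $\lambda_1\ge\dots\ge\lambda_k$ and that
all ratios $q_{ij}/q$ converge. Let $i$ be the largest index such that
$\lim q_{ij}/q>0$ for some $j\ne i$. Every such $j$ is smaller than $i$. Thus
(B3) and the definition of $q_{ij}$ give
\begin{equation}\label{pick}
\int hZ_i\ge cq,\qquad (\lambda_i/D)^{2\beta}\le C\sqrt q .
\end{equation}

Fix $M\ge2$, and let $\chi$ be a standard cutoff function equal to $1$ on
$B_{MD}$ and supported in $B_{2MD}$. Testing \eqref{eq-z} with $\chi Z_i$, we
obtain
\begin{align*}
\int hZ_i={}&\int f\chi Z_i+\int h(1-\chi)Z_i
-\int\bigl(u_n^p-\sigma^p-pW_i^{p-1}z\bigr)\chi Z_i\\
&-\int z\bigl(2\nabla\chi\cdot\nabla Z_i+Z_i\Delta\chi\bigr).
\end{align*}
Since $\lambda_i/D\to0$, we have $\|\chi Z_i\|_2=o(D)$. So the first term on
the right is $o(q)$. The second is $o(q)$ by \eqref{est-h}, because
$\|(1-\chi)Z_i\|_{p+1}\le C(\lambda_i/D)^{2\beta}$. Using
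$0\le(\sigma^{p-1}-W_i^{p-1})W_i\le h$, we bound the third term by
$$C\int\bigl(\sigma^{p-1}z^2+|z|^{p+1}+h|z|\bigr)=o(q).$$
On the support of $\nabla\chi$ we have
$|Z_i|+MD|\nabla Z_i|\le C\lambda_i^{2\beta}(MD)^{2-N}$. By H\"older's
inequality, the fourth term is at most
$$C\Bigl(\frac{\lambda_i}{MD}\Bigr)^{2\beta}\|z\|_{p+1}\le CM^{-2\beta}q,$$
with $C$ independent of $M$. For large $M$ these bounds contradict
\eqref{pick}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm2}}

Set
$$I_n:=[-2^{n+1},-2^n],\qquad d_n:=\int_{-\infty}^{-2^n}\|u_t\|_2^2,\qquad
b_n:=(2^nd_n)^{1/2}.$$
The inequality $\|u_t(t)\|_2\le2^{1-n}b_n$ holds on at least three quarters of
$I_n$. Choose a good sequence $t_n\in I_n$ satisfying it. Let $q_n$ and $D_n$
be the quantities $q$ and $D$ for $u(t_n)$, and let $\ell_n$ be the smallest of
the scales $\lambda_i$. After rescaling around the corresponding bubble,
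$u(t_n)$ converges weakly to $W$. Hence
\begin{equation}\label{height}
\|u(t_n)\|_\infty\ge c\,\ell_n^{-2\beta}.
\end{equation}
By \eqref{dissip}, $d_{n+1}\le kJ(W)-J(u(t_n))$. So Lemma~\ref{lem-Loj} gives,
for large $n$ and with a new sequence $\eps_n\to0$,
\begin{equation}\label{recur}
b_{n+1}^2\le\eps_nD_nb_n,\qquad q_n\le2^{-n}D_nb_n .
\end{equation}

Fix $n_0$ so large that \eqref{avgrad} holds for $t\le-2^{n_0}$ and
$J(u(t_{n_0}))>(k-\frac18)J(W)$. We claim that
\begin{equation}\label{DS}
D_n\le CS_n,\qquad\text{where }\ S_n:=1+\sum_{j=n_0}^nb_j .
\end{equation}
Let $J_R(z):=\int e(z)G_R$, with $G_R$ as in the proof of
Lemma~\ref{lem-finite}. Then
$$\frac d{dt}J_R(u)=-\int u_t^2G_R-\int u_t\nabla u\cdot\nabla G_R
\le\frac1R\|u_t\|_2\|\nabla u\|_2 .$$
By \eqref{avgrad}, the integral of the right-hand side over $I_j$ is at most
$Cb_j/R$. Taking $R=MS_n$ with a large constant $M$, we get
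$$J_R(u(t_n))\ge J_R(u(t_{n_0}))-C/M\ge(k-\tfrac14)J(W).$$
On the other hand, $e(u(t_n))-\sum_ie(W_i)\to0$ in $L^1$, so
$J_R(u(t_n))=\sum_iJ_R(W_i)+o(1)$. The monotonicity of $\Theta$ for the steady
state $W_i$ shows that $J_R(W_i)\le\cE(W_i)=J(W)$. Consequently
$J_R(W_i)\ge J(W)/2$ for every $i$ and large $n$. Since
$J_R(W_{\xi,\lambda})\to0$ as $(|\xi|+\lambda)/R\to\infty$, this proves
\eqref{DS}.

From \eqref{recur} and \eqref{DS} we get $b_{n+1}=o(S_n)$, that is,
$S_{n+1}/S_n\to1$. Therefore
\begin{equation}\label{slow}
D_n+b_n\le2^{o(n)},\qquad q_n\le2^{-n+o(n)} .
\end{equation}
If $k\ge2$, then $\ell_n^{4\beta}\le CD_n^{4\beta}q_n\le2^{-n+o(n)}$. By
\eqref{height}, $\|u(t_n)\|_\infty\ge|t_n|^{1/2-o(1)}$, which contradicts
\eqref{growth}.

Thus $k=1$. The last part of Lemma~\ref{lem-Loj} and \eqref{slow} give
$$d_{n+1}\le CD_n^22^{-n}d_n\le2^{-n/2}d_n$$
for large $n$. So $b_n$ decays faster than any power of $2^{-n}$, and $D_n$ is
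bounded by \eqref{DS}. Since $\int_{I_n}\|u_t\|_2\le b_n$, there is a function
$u_-$ such that $\|u(t)-u_-\|_2=O(|t|^{-m})$ for every $m$.

Along a subsequence, the center of the bubble tends to some $\xi$ and
$\ell_n\to\lambda\ge0$. Then $u_-=W_{\xi,\lambda}$ if $\lambda>0$, and $u_-=0$
if $\lambda=0$. In both cases $u-u_-$ solves a linear heat equation whose
potential is $O(|t|^{\gamma(p-1)})$. The $L^2$--$L^\infty$ estimate on time
intervals of length $|t|^{-\gamma(p-1)}$ shows that
$\|u(t)-u_-\|_\infty=O(|t|^{-m})$ for every $m$. By \eqref{height}, the case
$\lambda=0$ is impossible. Hence \eqref{fast} holds after a translation and a
scaling, and Proposition~\ref{prop-Q} gives alternative (i). \qed

%-----------------------------------------------------------------
\section{Proof of Theorem~\ref{thm1}}\label{sec-1}

In this section $N=3$ and $p=5$. The main task is to prove that
$\cE(u)<\infty$. Consider the energy of $u$ in a fixed ball, and let $m(t)$ be
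the integral of $u$ over the ball. We show that the energy flux into the ball
is at most half of the dissipation plus $Cm^2$, whatever the number of
bubbles. We also show that a large energy forces a dissipation much larger
than $(\min u)^2$. Both estimates hold for arbitrary positive functions. The
heat equation links them, because it gives $\min u(t)\ge c\,m(t-1)$. As a
result, a large energy would have to become infinite in finite backward time.
Once $\cE(u)<\infty$ is known, it remains to treat case (ii) of
Theorem~\ref{thm2}.

\subsection{Two estimates for positive functions}

Let $u$ be any smooth positive function on a ball in $\R^3$, and set
\begin{gather*}
f:=\Delta u+u^5,\qquad w:=u^{-2},\qquad P:=\frac{|\nabla w|^2+4/3}w,\qquad
\Sigma:=\frac1w\Bigl(\nabla^2w-\frac P2I\Bigr),\\
\Pi:=u^2P=4|\nabla\log u|^2+\frac43u^4,\qquad
A:=u^2\bigl(\Sigma-(\tr\Sigma)I\bigr).
\end{gather*}
For a bubble, $\Sigma=0$ and $P$ is constant. Direct computation gives
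$\tr\Sigma=-2f/u$, $\nabla P=2\Sigma\nabla w$, and
$$A=6\nabla u\otimes\nabla u-2u\nabla^2u
-\Bigl(2|\nabla u|^2+\frac23u^6-2uf\Bigr)I .$$
It follows that
\begin{gather}
\dv A=8f\nabla u,\label{divA}\\
\dv(A\nabla w)=|\Sigma|^2-4\frac{f^2}{u^2}
+\frac fu\bigl(2\Pi-16|\nabla\log u|^2\bigr),\label{Obata}
\end{gather}
and
\begin{equation}\label{pointwise}
u\le\sqrt P,\quad u|\nabla w|\le\sqrt P,\quad
|\nabla u|\le\tfrac12u^2\sqrt P,\quad u|\nabla\sqrt P|\le|\Sigma|,\quad
|A|\le Cu^2|\Sigma| .
\end{equation}
For $f=0$, \eqref{Obata} is the identity of Obata \cite{Ob}; see also
\cite{GS,BV}, and \cite{CFP} for the formulation with the function $P$. The
first estimate below is an integral version, with a right-hand side in $L^2$,
of Schoen's Harnack inequality (see \cite{LZ}).

\begin{lemma}\label{lem-local}
Let $u$ be smooth and positive on $\bar B_2$, and assume that
$\|f\|_{L^2(B_2)}\le\phi:=\min_{\bar B_1}u$. Then, with an absolute constant
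$C$,
\begin{equation}\label{loc1}
\int_{B_{1/2}}\bigl(|\nabla u|^2+u^6+\phi u^7\bigr)\le C,
\end{equation}
and every symmetric matrix field $M\in C^1_c(B_{1/2})$ satisfies
\begin{equation}\label{loc2}
\Bigl|\int A:M\Bigr|\le C\phi^2\|M\|_{C^1} .
\end{equation}
\end{lemma}

\begin{proof}
The solution of $-\Delta z=|f|$ in $B_2$ with zero boundary values satisfies
$0\le z\le C\phi$, and $u+z$ is superharmonic. The weak Harnack inequality
gives $\|u\|_{L^2(B_{3/2})}\le C\phi$. Testing the relation $\Delta u+u^5=f$
with a cutoff function, we find
\begin{equation}\label{mass}
\int_{B_1}u^5\le C\phi,\qquad\text{hence also}\quad\phi\le C .
\end{equation}
Below, $\eta\in C_c^\infty(B_1)$ is an arbitrary cutoff function, and constants
may depend on $\eta$. Set $g:=|f|/\phi$ and $H:=\phi uP$. In $B_1$ we have
$$\|g\|_{L^2(B_1)}\le1,\qquad |f|/u\le g,\qquad \phi^2P\le H\le\Pi,\qquad
|f|\Pi/u=gH .$$

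Multiplying $\Delta u+u^5=f$ by $\zeta^2/u$, where $\zeta\in C^1_c(B_1)$, we
get
$$\int\Pi\zeta^2\le C\int\bigl(|\nabla\zeta|^2+g\zeta^2\bigr).$$
The choice $\zeta=\eta$ bounds $\Pi$ in $L^1_{loc}(B_1)$. The choice
$\zeta=\phi\sqrt P\,\eta$ and \eqref{pointwise} give
$$\int H^2\eta^2\le C\int\bigl(|\Sigma|^2\eta^2+\Pi|\nabla\eta|^2
+gH\eta^2\bigr).$$
Hence $\|H\eta\|_2\le C+C\|\Sigma\eta\|_2$. Next we integrate \eqref{Obata}
against $\eta^2$ and use $|A\nabla w|\le C|\Sigma|\sqrt\Pi$. This gives
$$\|\Sigma\eta\|_2^2\le C+C\|H\eta\|_2+C\|\Sigma\eta\|_2 .$$
Combining the last two bounds, we obtain
\begin{equation}\label{Sigma}
\|\Sigma\eta\|_2+\|H\eta\|_2\le C .
\end{equation}
Testing $\Delta u+u^5=f$ with $\phi P\eta^2$ and using \eqref{pointwise}, we
find
$$\phi\int u^7\eta^2\le\phi\int u^5P\eta^2
\le\int H\eta\bigl(g\eta+|\Sigma|\eta+\sqrt\Pi\,|\nabla\eta|\bigr)\le C .$$
With \eqref{mass} and the Cauchy--Schwarz inequality, this bounds
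$\int u^6\eta^2$. The gradient bound in \eqref{loc1} then follows from the
identity
\begin{equation}\label{Cacc}
\int|\nabla(u\zeta)|^2=\int\bigl(u^6\zeta^2+u^2|\nabla\zeta|^2-fu\zeta^2\bigr).
\end{equation}

To prove \eqref{loc2}, assume $\|M\|_{C^1}\le1$. Let $\chi_0$ be a cutoff
function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$\chi:=\chi_0(\phi\sqrt P/\theta)$, where $\theta>0$ is a small constant. By
\eqref{pointwise},
\begin{equation}\label{gradchi}
u|\nabla\chi|\le C_\theta\phi|\Sigma| .
\end{equation}
On the support of $\chi$ we have $u\le2\theta/\phi$. By \eqref{mass}, the
integral of $u^6$ over the part of this support in $B_1$ is at most $C\theta$.
So \eqref{Cacc} with $\zeta=\chi\eta$, together with \eqref{Sigma} and
\eqref{gradchi}, gives
$$\|\nabla(u\zeta)\|_2^2\le C\theta^{2/3}\|u\zeta\|_6^2+C_\theta\phi^2 .$$
Fix $\theta$ so small that the first term is absorbed by the Sobolev
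inequality. Then $\|u\chi\|_{L^6(B_{1/2})}\le C\phi$, and therefore
$$\int_{B_{1/2}}\chi^2|A|\le C\|\Sigma\|_{L^2(B_{1/2})}
\|u\chi\|_{L^4(B_{1/2})}^2\le C\phi^2 .$$

For the remaining part we use the vector field $V:=2\nabla w/P$, which equals
$x-\xi$ when $u=W_{\xi,\lambda}$. We have $|V|\le2/(u\sqrt P)$ and
$$\nabla V-I=\frac{2w\Sigma}P-\frac{4\nabla w\otimes\Sigma\nabla w}{P^2},\qquad
|\nabla V-I|\le\frac{6|\Sigma|}{u^2P}.$$
On the support of $1-\chi^2$ we have $1/\sqrt P\le C\phi$. Hence, on this set,
$$|A||\nabla V-I|\le C\phi^2|\Sigma|^2,\qquad |A||V|\le C\phi u|\Sigma|,\qquad
|\nabla u||V|\le u .$$
Expanding the identity $\int\dv\bigl((1-\chi^2)AMV\bigr)=0$ and using
\eqref{divA} and \eqref{gradchi}, we conclude that
$$\Bigl|\int(1-\chi^2)A:M\Bigr|
\le C\int_{B_{1/2}}\bigl(\phi^2|\Sigma|^2+\phi u|\Sigma|+|f|u\bigr)
\le C\phi^2 .\qedhere$$
\end{proof}

We now remove the restriction on $f$. Let $\psi(x):=(1-|x|^2)_+^8$.

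\begin{proposition}\label{prop-ell}
Let $u$ be smooth and positive on $\bar B_1$. Set $F:=\int f^2\psi$,
$m:=\int_{B_1}u$ and $\phi:=\min_{\bar B_1}u$. Then, with an absolute constant
$C$,
\begin{gather}
\Bigl|\int f\nabla u\cdot\nabla\psi\Bigr|\le\frac12F+Cm^2,\label{flux}\\
\int|\nabla u|^2\psi\le C+C\phi^{-2}F.\label{count}
\end{gather}
\end{proposition}

\begin{proof}
For $x\in B_1$ set $d(x):=1-|x|$. Let $r(x)$ be the largest
$r\in(0,d(x)/4]$ such that
\begin{equation}\label{stop}
\sqrt r\,\|f\|_{L^2(B_{2r}(x))}\le\min_{\bar B_r(x)}u .
\end{equation}
This is the hypothesis of Lemma~\ref{lem-local} for the function
$r^{1/2}u(x+r\,\cdot)$. If $r(x)<d(x)/4$, equality holds in \eqref{stop} at
$r=r(x)$. Condition \eqref{stop} passes from a ball to any ball contained in
it, so the function $r$ is $1$-Lipschitz.

By Vitali's lemma there are points $x_j$, with $r_j:=r(x_j)$, such that the
balls $B_{r_j/20}(x_j)$ are disjoint and the balls $B_{r_j/4}(x_j)$ cover
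$B_1$. Since $r$ is $1$-Lipschitz, there is a locally finite partition of unity
$\varphi_j\in C_c^\infty(B_{r_j/2}(x_j))$ with $|\nabla\varphi_j|\le C/r_j$.
Write
$$d_j:=d(x_j),\quad\phi_j:=\min_{\bar B_{r_j}(x_j)}u,\quad
F_j:=\int_{B_{2r_j}(x_j)}f^2,\quad m_j:=\int_{B_{r_j/20}(x_j)}u .$$
On $B_{2r_j}(x_j)$ the function $d$ is comparable to $d_j$. The balls
$B_{2r_j}(x_j)$ with $r_j$ in a given dyadic range have bounded overlap.
Summing over these ranges, we get
\begin{equation}\label{overlap}
\sum_{r_j<\eps d_j}r_jd_j^7F_j\le C\eps F\qquad(0<\eps\le1/4).
\end{equation}

By \eqref{divA} and the rescaled form of \eqref{loc2},
$$8\Bigl|\int f\nabla u\cdot\nabla\psi\Bigr|
=\Bigl|\sum_j\int A:\varphi_j\nabla^2\psi\Bigr|\le C\sum_jd_j^6r_j\phi_j^2 .$$
If $r_j<\eps d_j$, then $\phi_j^2=r_jF_j$. By \eqref{overlap}, these terms
contribute at most $C\eps F$. If $r_j\ge\eps d_j$, then
$\phi_j\le Cr_j^{-3}m_j$ gives $d_j^6r_j\phi_j^2\le C\eps^{-5}m_j^2$. Since
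$\sum m_j\le m$, a small $\eps$ yields \eqref{flux}.

By \eqref{loc1}, $\int|\nabla u|^2\psi\le C\sum_jd_j^8$. The terms with
$r_j=d_j/4$ have a bounded sum, because the balls $B_{r_j/20}(x_j)$ are
disjoint. For the other terms, $1=r_jF_j/\phi_j^2\le r_jF_j/\phi^2$. Now
\eqref{overlap} with $\eps=1/4$ gives \eqref{count}.
\end{proof}

\subsection{A universal bound for the Gaussian energy}

\begin{proposition}\label{prop-bound}
Let $u$ be a positive solution of \eqref{eq} with $N=3$, $p=5$ and $T>0$.
Assume that $\int_{-\infty}^0\|u(t)\|_\infty^{-2}\,dt=\infty$. Then $\cE(u)$ is
bounded by an absolute constant.
\end{proposition}

\begin{proof}
All constants in this proof are absolute. We apply Proposition~\ref{prop-ell}
to $u(t)$, so that $f=u_t$ and $F$, $m$, $\phi$ are functions of $t$. Set
$K(t):=\int e(u)\psi$ and $M(t):=\|u(t)\|_\infty$. By \eqref{flux},
$$K'=-F-\int u_t\nabla u\cdot\nabla\psi\le-\frac12F+Cm^2 .$$
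Since $\int u^5\psi=\int f\psi-\int u\Delta\psi$, we also have
$$2K\le\int|\nabla u|^2\psi
=\int\Bigl(u^6\psi-fu\psi+\frac12u^2\Delta\psi\Bigr)\le CM(\sqrt F+m).$$
Together these give
$$K'\le-\frac14F-c\,\frac{K_+^2}{M^2}+C_1m^2 .$$
Define
$$\Phi(t):=K(t)-C_1\int_{t-1}^tm^2 .$$
As $u$ is a positive supersolution of the heat equation,
$\phi(t)\ge c\,m(t-1)$. By \eqref{count}, there is therefore $C_2>0$ such that
$K(t)\ge C_2$ implies $F(t)\ge4C_1m(t-1)^2$. Since $\Phi\le K$, we conclude
that
$$\Phi'\le-c\,\Phi^2/M^2\qquad\text{whenever }\Phi\ge C_2 .$$
If $\Phi(t_0)>C_2$ for some $t_0$, then $\Phi>C_2$ on $(-\infty,t_0]$.
Integration gives $1/\Phi(t_0)\ge c\int_{-\infty}^{t_0}M^{-2}=\infty$, which is
absurd. Hence $\Phi\le C_2$.

By \eqref{Kaplan}, the integrals of $u(t)$ over unit balls are bounded for
$t\le-1$. Thus $K(t)\le C$ for $t\le-1$. Testing \eqref{eq} with a cutoff
function in $x$ also bounds $u$ in $L^5(B_1\times(-4,-1))$, hence in $L^2$ of
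this cylinder. Now integrate the identity
$$\frac12\frac d{dt}\int u^2\psi
=2\int|\nabla u|^2\psi-6K+\frac12\int u^2\Delta\psi$$
against a cutoff function in $t$. The same argument applies to all spatial
translates of $u$, and we obtain
$$\int_{-3}^{-2}\int_{B_{1/2}(a)}\bigl(|\nabla u|^2+u^2\bigr)\le C
\qquad(a\in\R^3).$$
So $\Theta_{0,0}(-2)\le\int_{-3}^{-2}\Theta_{0,0}\le C$. The hypotheses are
invariant under scaling, hence $\Theta_{0,0}(t)\le C$ for all $t<0$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm1}}

We may assume $T>0$. By \eqref{growth} and Proposition~\ref{prop-bound},
$\cE(u)<\infty$. In view of Theorem~\ref{thm2}, it remains to show that $u$ is
independent of $x$ if $v=v_{0,0}$ tends to $\kappa$ as $s\to-\infty$.

We first prove that $v$ is bounded. Let $v_n=v(s_n)$ along a good sequence.
From $u(t)\ge e^{|t|\Delta}u(2t)$ and $v\to\kappa$ we get $v_n\ge c$ on $B_1$.
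By \eqref{eq-v} and \eqref{goodbd}, $\Delta v_n+v_n^5$ is bounded in
$L^2(B_1)$. Hence $v_n$ satisfies \eqref{stop} at the origin for a small $r$
independent of $n$. By \eqref{loc1}, $v_n$ is bounded in $L^7(B_{r/2})$.
Together with \eqref{conc}, this gives
$\int v_n^6\varrho\to\int\kappa^6\varrho$. So, by \eqref{dE},
$$\cE(u)=E(\kappa)=\frac{\pi^{3/2}}3<\frac{\sqrt3\,\pi^2}4=J(W).$$
Suppose that $|t|^{1/4}\|u(t)\|_\infty$ is unbounded for $t<0$. Applying the
doubling lemma to the function $t\mapsto\|u(t)\|_\infty^2$ and rescaling, we
obtain a positive bounded entire solution $U$. By Lemma~\ref{lem-center} and
dominated convergence, $\cE(U)\le\cE(u)<J(W)$. This contradicts
Lemma~\ref{lem-limit}. Thus $v$ is bounded.

We are now in the situation of the Liouville theorem of Merle and Zaag
\cite{MZ}, which is used at $p=p_S$ in \cite{CMR2}. Since \cite{MZ} assumes
$p<p_S$, we include a short version of their argument.

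Let $\|\cdot\|$ and $\langle\cdot\rangle$ denote the $L^2$-norm and the mean
with respect to the probability measure $\varrho\,dy/\!\int\varrho$. The
function $\varphi:=v-\kappa$ solves
$$\varphi_s=\Delta\varphi-\frac y2\cdot\nabla\varphi+\varphi+\cN(\varphi),$$
where now $\cN(\varphi):=(\kappa+\varphi)^5-\kappa^5-5\kappa^4\varphi
=10\kappa^3\varphi^2+O(|\varphi|^3)$ is nonnegative. The linear part has the
eigenvalue $1-j/2$ on the Hermite polynomials of degree $j$. The function
$\varphi$ is bounded and tends to zero in measure as $s\to-\infty$. By the
compactness of the embedding $H^1_\varrho\subset L^2_\varrho$,
\begin{equation}\label{small}
\langle|\varphi|z^2\rangle\le o(1)\bigl(\|z\|^2+\|\nabla z\|^2\bigr)
\quad\text{uniformly in }z\in H^1_\varrho .
\end{equation}
Expanding the inequality $E(v)\le\cE(u)=E(\kappa)$ and using \eqref{small}, we
get
\begin{equation}\label{freq}
\|\nabla\varphi\|^2\le(1+o(1))\|\varphi\|^2 .
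\end{equation}
Moreover, \eqref{Kaplan} with arbitrary centers gives
\begin{equation}\label{Kap2}
\int\varphi(y,s)\varrho(y-a)\,dy\le0\qquad(a\in\R^3).
\end{equation}

Set $\alpha:=\langle\varphi\rangle\le0$ and $z:=\varphi-\alpha$. Suppose that
$u$ depends on $x$. By forward uniqueness, $z(s)\ne0$ for all large negative
$s$. The Poincar\'e inequality $\|\nabla z\|^2\ge\frac12\|z\|^2$ and
\eqref{small} yield
$$\frac12\frac d{ds}\|z\|^2=\|z\|^2-\|\nabla z\|^2
+\bigl\langle(\cN(\varphi)-\cN(\alpha))z\bigr\rangle
\le\Bigl(\frac12+o(1)\Bigr)\|z\|^2 .$$
Also, $\alpha'=\alpha+O(\alpha^2+\|z\|^2)$. Hence $\vartheta:=-\alpha/\|z\|\ge0$
satisfies $\vartheta'\ge\vartheta/4-o(1)$. Integrating backward, we find that
$\vartheta\to0$ as $s\to-\infty$.

By \eqref{freq}, every sequence $s_n\to-\infty$ has a subsequence along which
$\varphi/\|\varphi\|$ converges in $L^2_\varrho$ to some $\bar\varphi$. We have
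$\|\bar\varphi\|=1$, $\|\nabla\bar\varphi\|\le1$ and
$\langle\bar\varphi\rangle=0$. By \eqref{Kap2}, the function
$a\mapsto\int\bar\varphi(y)\varrho(y-a)\,dy$ has a maximum at $a=0$. So
$\bar\varphi$ is also orthogonal to the linear functions. The inequality
$\|\nabla\bar\varphi\|\le\|\bar\varphi\|$ now forces
$$\bar\varphi=y\cdot By-2\tr B$$
with a symmetric matrix $B\ne0$, and \eqref{Kap2} gives $B\le0$. For
$H_2(y):=|y|^2-6$ we compute
$$\langle\bar\varphi H_2\rangle=8\tr B<0,\qquad
\langle\bar\varphi^2H_2\rangle=64|B|^2>0 .$$

Let $b(s):=\langle\varphi H_2\rangle$, so that
$b'=\langle\cN(\varphi)H_2\rangle$. Along the subsequence,
$\cN(\varphi)/\|\varphi\|^2\to10\kappa^3\bar\varphi^2$ in $L^1(\varrho\,dy)$.
Since $\cN\ge0$ and $H_2$ is bounded below, Fatou's lemma gives
$\liminf b'/\|\varphi\|^2>0$. The sequence $s_n$ was arbitrary, so $b<0$ and
$b'>0$ for all large negative $s$. This contradicts $b(-\infty)=0$. Hence $u$
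is independent of $x$, and $u=\kappa(T^*-t)^{-1/4}$ for some $T^*$. \qed

%-----------------------------------------------------------------
\section{Further results and applications}\label{sec-appl}

For $p<p_S$, Theorem~\ref{thm-sub} and the method of \cite{PQS2} bound every
positive solution in any domain by a power of the parabolic distance to the
boundary. At $p=p_S$ the bubbles violate this bound. In three dimensions,
Corollary~\ref{cor1} shows that they are the only obstruction. No boundary
condition or energy bound is needed.

\begin{theorem}\label{thm-univ}
For every $\eps\in(0,1)$ there is $C=C(\eps)$ with the following property. Let
$\Omega\subset\R^3$ be open, let $u$ be a positive classical solution of
$u_t=\Delta u+u^5$ in $\Omega\times(0,T)$, and let $(x_0,t_0)$ be a point of
this set. Put
$$d:=\min\bigl\{\operatorname{dist}(x_0,\partial\Omega),\ \sqrt{t_0},\
\sqrt{T-t_0}\bigr\}.$$
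Then either $u(x_0,t_0)\le Cd^{-1/2}$, or there are $\lambda\in(0,\eps d/4)$
and $(\xi,\tau)$ with $|\xi-x_0|+\sqrt{|\tau-t_0|}\le d/2$ such that
\begin{equation}\label{near}
\bigl|\lambda^{1/2}u(\xi+\lambda x,\tau+\lambda^2t)-W(x)\bigr|\le\eps
\quad\text{for }\ |x|+\sqrt{|t|}\le1/\eps .
\end{equation}
\end{theorem}

\begin{proof}
Suppose that the statement fails. After translating and scaling, we have
solutions $u_n$ on the set $|x|+\sqrt{|t|}<1$ with $u_n(0,0)\to\infty$, for
which the second alternative fails with $(x_0,t_0)=(0,0)$ and $d=1$. Apply the
doubling lemma in the set $|x|+\sqrt{|t|}<1/4$. It gives points $(x_n,t_n)$ in
this set and numbers $\ell_n\to0$ such that a subsequence of
$\ell_n^{1/2}u_n(x_n+\ell_nx,t_n+\ell_n^2t)$ converges locally uniformly to a
bounded entire solution $U\ge0$ with $U(0,0)=1$. By the strong maximum
principle and forward uniqueness, $U>0$.

By Corollary~\ref{cor1}, $U(t)$ converges uniformly to a bubble as
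$t\to-\infty$. So $U$ satisfies \eqref{near}, with $\eps/2$ on the right-hand
side, for suitable $\xi$, $\lambda$ and $\tau$. Scaling back, we see that $u_n$
satisfies the second alternative for large $n$, a contradiction.
\end{proof}

Taking $\Omega=\R^3$ and $T=\infty$, we obtain a nonradial counterpart, at the
critical exponent, of the statement on global solutions in
\cite[Theorem~5.1]{PQ}.

\begin{corollary}
Let $u$ be a positive solution of $u_t=\Delta u+u^5$ in $\R^3\times(0,\infty)$
with $\limsup_{t\to\infty}t^{1/4}\|u(t)\|_\infty=\infty$. Then there are
$t_n\to\infty$, $\xi_n\in\R^3$ and $\lambda_n=o(\sqrt{t_n})$ such that
$$\lambda_n^{1/2}u(\xi_n+\lambda_nx,t_n+\lambda_n^2t)\to W(x)$$
locally uniformly in $\R^3\times\R$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{Ba} A. Bahri, \textit{Critical points at infinity in some variational
problems}, Pitman Res. Notes Math. 182, Longman, 1989.

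\bibitem{BC} A. Bahri and J.-M. Coron, On a nonlinear elliptic equation
involving the critical Sobolev exponent: the effect of the topology of the
domain, \textit{Comm. Pure Appl. Math.} \textbf{41} (1988), 253--294.

\bibitem{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality,
\textit{J. Funct. Anal.} \textbf{100} (1991), 18--24.

\bibitem{BV} M.-F. Bidaut-V\'eron, Initial blow-up for the solutions of a
semilinear parabolic equation with source term, in: \textit{\'Equations aux
d\'eriv\'ees partielles et applications}, Gauthier-Villars, 1998, 189--198.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and
local behavior of semilinear elliptic equations with critical Sobolev growth,
\textit{Comm. Pure Appl. Math.} \textbf{42} (1989), 271--297.

\bibitem{CFP} G. Ciraolo, A. Farina and C. C. Polvara, Classification results,
rigidity theorems and semilinear PDEs on Riemannian manifolds: a $P$-function
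approach, preprint, 2024.

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, Dynamics near the ground
state for the energy critical nonlinear heat equation in large dimensions,
\textit{Comm. Math. Phys.} \textbf{352} (2017), 215--285; arXiv:1604.08323.

\bibitem{CMR2} C. Collot, F. Merle and P. Rapha\"el, Stability of ODE blow-up
for the energy critical semilinear heat equation, \textit{C. R. Math. Acad.
Sci. Paris} \textbf{355} (2017), 65--79.

\bibitem{DSW} B. Deng, L. Sun and J. Wei, Sharp quantitative estimates of
Struwe's decomposition, \textit{Duke Math. J.} \textbf{174} (2025);
arXiv:2103.15360.

\bibitem{FY} M. Fila and E. Yanagida, Homoclinic and heteroclinic orbits for a
semilinear parabolic equation, \textit{Tohoku Math. J.} \textbf{63} (2011),
561--579.

\bibitem{GS} B. Gidas and J. Spruck, Global and local behavior of positive
solutions of nonlinear elliptic equations, \textit{Comm. Pure Appl. Math.}
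\textbf{34} (1981), 525--598.

\bibitem{GK85} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of
semilinear heat equations, \textit{Comm. Pure Appl. Math.} \textbf{38} (1985),
297--319.

\bibitem{GK87} Y. Giga and R. V. Kohn, Characterizing blowup using similarity
variables, \textit{Indiana Univ. Math. J.} \textbf{36} (1987), 1--40.

\bibitem{KM} K. Kim and F. Merle, Rigidity results in multi-bubble dynamics for
non-radial energy-critical heat equation, arXiv:2601.12517.

\bibitem{LZ} Y. Y. Li and M. Zhu, Yamabe type equations on three dimensional
Riemannian manifolds, \textit{Commun. Contemp. Math.} \textbf{1} (1999), 1--50.

\bibitem{MZ} F. Merle and H. Zaag, Optimal estimates for blowup rate and
behavior for nonlinear heat equations, \textit{Comm. Pure Appl. Math.}
\textbf{51} (1998), 139--196.

\bibitem{Ob} M. Obata, The conjectures on conformal transformations of
Riemannian manifolds, \textit{J. Differential Geom.} \textbf{6} (1971),
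247--258.

\bibitem{PQ} P. Pol\'a\v cik and P. Quittner, Entire and ancient solutions of a
supercritical semilinear heat equation, \textit{Discrete Contin. Dyn. Syst.}
\textbf{41} (2021), 413--438; arXiv:1907.07873.

\bibitem{PQS1} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and
decay estimates in superlinear problems via Liouville-type theorems. I.
Elliptic equations and systems, \textit{Duke Math. J.} \textbf{139} (2007),
555--579.

\bibitem{PQS2} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, Singularity and
decay estimates in superlinear problems via Liouville-type theorems. II.
Parabolic equations, \textit{Indiana Univ. Math. J.} \textbf{56} (2007),
879--908.

\bibitem{Q} P. Quittner, Optimal Liouville theorems for superlinear parabolic
problems, \textit{Duke Math. J.} \textbf{170} (2021), 1113--1136.

\bibitem{QS} P. Quittner and Ph. Souplet, \textit{Superlinear parabolic
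problems. Blow-up, global existence and steady states}, Birkh\"auser, 2007.

\bibitem{St} M. Struwe, A global compactness result for elliptic boundary value
problems involving limiting nonlinearities, \textit{Math. Z.} \textbf{187}
(1984), 511--517.

\bibitem{SWZ} L. Sun, J. Wei and Q. Zhang, Bubble towers in the ancient
solution of energy-critical heat equation, arXiv:2109.02857.

\bibitem{To} P. Topping, Repulsion and quantization in almost-harmonic maps,
and asymptotics of the harmonic map flow, \textit{Ann. of Math.} \textbf{159}
(2004), 465--534.

\bibitem{WW} K. Wang and J. Wei, Refined blowup analysis and nonexistence of
Type II blowups for an energy critical nonlinear heat equation,
arXiv:2101.07186.

\bibitem{WWW} K. Wang, J. Wei and K. Wu, A Liouville theorem for supercritical
Fujita equation and its applications, arXiv:2501.03574.

\end{thebibliography}
\end{document}
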